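\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mk}{\mathfrak}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}
\title{Stability of Kerr-de Sitter Black Holes with Collisionless Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that slowly rotating Kerr-de Sitter black holes are nonlinearly asymptotically stable as solutions of the Einstein-Vlasov system, without symmetry assumptions. For massless particles the result extends to every subextremal black hole that is mode stable in vacuum. Massive particles must avoid an explicit interval of energies, which cannot be shortened and is empty exactly when $\Lambda\mk m^2>4/5625$. The main ingredient is an estimate for the stress-energy tensor at normally hyperbolic trapping which loses no derivatives of the metric.
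\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Fix $\Lambda>0$ and subextremal Kerr-de Sitter parameters $b_0=(\mk m,\mk a)$, with event horizon $r=r_e$ and cosmological horizon $r=r_c$. For $\mk a=0$, subextremality means $0<9\Lambda\mk m^2<1$. We work on
\[
M=[0,\infty)_t\times X,\qquad X=[r_e-\epsilon_X,r_c+\epsilon_X]_r\times\mathbb S^2,
\]
in coordinates that are regular across both future horizons. For $b$ near $b_0$, the Kerr-de Sitter metrics $g_b$ form a smooth family of $t$-independent metrics on $M$ of signature $(-,+,+,+)$. The slices $t=\mathrm{const}$ and the lateral boundary are spacelike, and future causal curves leave $M$ through the latter. We write $g_0=g_{b_0}$. If $\mk a=0$, we use the four-parameter family of \cite{HV}, which allows any axis of rotation. If $\mk a\ne0$, we fix the axis and take $\partial_t$ to be the Killing field used in \cite{HPV}.

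We couple gravity to a gas of freely falling particles of mass $m\in\{0,1\}$. The phase space $\cP$ is $T^*X$ for $m=1$, and $T^*X$ without its zero section for $m=0$. For a metric $g$ near $g_0$, define $H(t,x,\xi)$ by requiring that $\zeta=-H\,dt+\xi$ satisfy $g^{-1}(\zeta,\zeta)=-m^2$ and that $p=g^{-1}\zeta$ be future directed. The Hamilton vector field $V$ of $H$ generates the geodesic flow parametrized by $t$. The Einstein-Vlasov system for $g$ and $f(t,x,\xi)\ge0$ is
\begin{equation}\label{EV}
\begin{gathered}
\Ric(g)-\Lambda g=\sT-\tfrac12(\operatorname{tr}_g\sT)g,\qquad(\partial_t+V)f=0,\\
\sT_{\mu\nu}=\int\zeta_\mu\zeta_\nu\,f\,\frac{d\xi}{p^t|\det g|^{1/2}} .
\end{gathered}
\end{equation}

Estimates at normally hyperbolic trapping \cite{WZ,Dy,Hi21,Jia} were developed with the stability of black holes in view. For waves they show that trapping costs very little regularity. For particles the cost seems prohibitive. Since $f$ is constant along geodesics, it does not decay. It is squeezed into a layer of width $e^{-\nu t}$ around the unstable manifold $\Gamma^u$ of the trapped set, where $\nu$ is the normal contraction rate, and its derivatives of order $n$ grow like $e^{n\nu t}$. Vector fields tangent to $\Gamma^u$ avoid this growth. But $\Gamma^u$ depends on the unknown metric, so commuting with them loses derivatives of $g$. We remove this obstacle.

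\subsection{The main result}
A \emph{generalized mode} is a smooth tensor $\sum_{j\le j_0}t^je^{-i\sigma t}v_j(x)$. We call $g_0$ \emph{mode stable} if every generalized mode with $\operatorname{Im}\sigma\ge0$ that solves the linearized \emph{vacuum} equation is the sum of a linearized Kerr-de Sitter metric and a Lie derivative of $g_0$. This holds for $\mk a=0$ by \cite{HV}.

For $\mk a=0$ and $m=1$, let $\cI$ be the set of energies $-\zeta(\partial_t)$ of the stable or marginally stable circular orbits of $g_0$. Explicitly,
\begin{equation}\label{interval}
\cI=\Big\{\frac{1-2\mk m/r-\Lambda r^2/3}{(1-3\mk m/r)^{1/2}}\ :\ r>6\mk m,\ \ 3\mk m(r-6\mk m)\ge\Lambda r^3(4r-15\mk m)\Big\}.
\end{equation}
This set is empty if $\Lambda\mk m^2>4/5625$, and is a compact subinterval of $(0,1)$ otherwise.

Initial data consist of a metric $h$ and a second fundamental form $k$ on $\{0\}\times X$ and a function $f_0\geq0$ on $\cP$, subject to the constraint equations. Let $(h_0,k_0,0)$ be the data of $g_0$.

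\begin{thm}\label{main}
Let $\cC\subset\cP$ be compact, and assume one of the following.
\begin{enumerate}
\item[(a)] $m=0$ and $g_0$ is mode stable (for instance $\mk a=0$).
\item[(b)]$m=1$, $\mk a=0$, and no point of $\cC$ has energy in $\cI$.
\end{enumerate}
Then there is $\alpha_0>0$ such that for every $N$ there are $s_0,\epsilon_0,C$ with the following property. For all smooth initial data with $\supp f_0\subset\cC$ and
\[
\epsilon:=\|(h-h_0,k-k_0,f_0)\|_{C^{s_0}}\le\epsilon_0,
\]
there are a smooth solution $(g,f)$ of \eqref{EV} on $M$ with these data and Kerr-de Sitter parameters $b$ such that
\begin{equation}\label{decay}
|b-b_0|+\sum_{j\le N}\sup_M e^{\alpha_0t}\big(|\nabla^j(g-g_b)|+|\nabla^j\sT|\big)\le C\epsilon .
\end{equation}
\end{thm}

Here and below, $\nabla$ and $|\cdot|$ on $M$ refer to the metric $dt^2+dr^2+g_{\mathbb S^2}$. The data allowed for $\mk a=0$ include a neighborhood of every sufficiently slowly rotating black hole. The restriction in (b) is sharp:

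\begin{prop}\label{sharp}
Let $m=1$, $\mk a=0$, and let $E_0$ be an interior point of $\cI$. The conclusion of Theorem \ref{main} is false if $\cC$ contains a neighborhood of the stable circular orbits of energy $E_0$.
\end{prop}

\begin{rmk}
For $\mk a=0$ the theorem is unconditional. For large $\mk a$, part (a) is conditional on vacuum mode stability, as is the vacuum theorem of \cite{HPV}; the matter requires no further hypothesis. The proof uses exponential decay and does not treat $\Lambda=0$.
\end{rmk}

\subsection{Previous works}
The vacuum stability of slowly rotating Kerr-de Sitter black holes is due to Hintz and Vasy \cite{HV}, and Fang \cite{Fa} gave a proof by a bootstrap argument. Hintz \cite{Hi18} included a Maxwell field. Hintz, Petersen and Vasy \cite{HPV} reached the full subextremal range assuming mode stability. For the full subextremal Kerr family, see \cite{Hi26,Sz}. We use the linear theory of \cite{HV,HPV} as a black box.

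Trapping estimates for waves go back to Wunsch and Zworski \cite{WZ} and Dyatlov \cite{Dy}. Hintz \cite{Hi21} proved them on dynamical spacetimes. Jia \cite{Jia} made the loss arbitrarily small by resolving the unstable manifold, and that work is our starting point.

Without symmetry, the Einstein-Vlasov system is understood near Minkowski space \cite{Ta,LT,FJS} and near expanding cosmologies \cite{Ri}. Linear Vlasov fields on fixed black holes are studied in \cite{ABJ,Bi}, and Bigorgne and Velozo Ruiz \cite{BV} estimated first derivatives on Schwarzschild using weights adapted to the unstable manifold. The closest nonlinear result is Velozo Ruiz's stability theorem for Schwarzschild with massless particles in spherical symmetry \cite{Ve}. We know of no earlier nonlinear stability theorem for a black hole with kinetic matter outside symmetry.

Our estimate describes $f$ by its level sets. This is the water-bag representation of plasma physics, see \cite{BBBB}. In general it breaks down when level sets fold. Near $\Gamma^u$ they never do, by the mechanism of Hadamard's graph transform. The red-shift commutation in Section \ref{s:wave} is due to Dafermos and Rodnianski \cite{DR}. The threshold $4/5625$ for the existence of stable circular orbits is known, see \cite{SH}.

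\subsection{Structure of this paper}
Section \ref{s:energy} proves high order estimates for transport and wave equations, with growth rates sublinear in the order. Section \ref{s:statement} lists dynamical assumptions and states the estimate for $\sT$, which is proved in Section \ref{s:proof}. Section \ref{s:app} verifies the assumptions and proves Theorem \ref{main} and Proposition \ref{sharp}.

\section{Energy Estimates}\label{s:energy}
\subsection{Sobolev spaces}
For $T\ge1$ and $\gamma>0$, put $M_T=[0,T]\times X$ and
\[
\|u\|_{s,\gamma}=\sum_{j\le s}\|e^{-\gamma t}\nabla^ju\|_{L^2(M_T)} .
\]
Time derivatives are included. No constant below depends on $T$.

On a compact manifold with corners, the Gagliardo-Nirenberg inequalities give
\begin{equation}\label{moser}
\Big\|\prod_i\nabla^{j_i}v_i\Big\|_{L^2}\lesssim\sum_i\|v_i\|_{H^n}\prod_{l\ne i}\|v_l\|_{L^\infty},\qquad\sum_ij_i\le n.
\end{equation}
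We also refer to \eqref{moser} for its usual consequences, Moser's estimates for compositions and commutators. By summing over time slabs of length between $1$ and $2$, they hold for the norms $\|\cdot\|_{n,\gamma}$ as well.

Let $\cK=\{\partial_t\}$ if $\mk a=0$, and $\cK=\{\partial_t,\partial_\varphi\}$ otherwise. These fields are Killing for every $g_b$.

\subsection{Transport equations}
\begin{defn}
A vector field $A_0$ on a compact manifold with corners $Y$ is \emph{weakly expanding} if it nowhere points strictly inward at $\partial Y$ and its flow satisfies $\sup_Y\|d\phi_{-t}\|\le C_\eta e^{\eta t}$ for all $t\ge0$, $\eta>0$. A function $c_0$ is then \emph{positive on average} if $\int_0^{t_1}c_0\circ\phi_{-\tau}\,d\tau>0$ on $Y$ for some $t_1>0$.
\end{defn}

\begin{rmk}\label{core}
Both inequalities need only be checked at points of the invariant set $\bigcap_{t\ge0}\phi_{-t}(Y)$. Indeed, a strict inequality at one fixed time persists in a neighborhood of that set. This neighborhood contains $\phi_{-t}(Y)$ for large $t$, and the inequality can be iterated there.
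\end{rmk}

Given a smooth bundle-valued function $\bu(t,y)$, consider the scalar equation
\begin{equation}\label{burgers}
\partial_t\Psi+A(y,\Psi,\bu)\cdot\nabla_y\Psi=B(y,\Psi,\bu),\qquad t_0\le t\le T,
\end{equation}
where $A$ and $B$ are smooth.

\begin{lmm}\label{transport}
Suppose that $A_0=A(\cdot,0,0)$ is weakly expanding, that $B(\cdot,0,0)=0$, and that $c_0=-\partial_\Psi B(\cdot,0,0)$ is positive on average. Suppose also that $A$ nowhere points strictly inward at $\partial Y$ when $(\Psi,\bu)$ is small. Then there are $c>0$ and positive numbers $\delta_n$ and $\gamma_n=o(n)$, $n\geq2$, with the following property.

If $\|\Psi(t_0)\|_{C^1}\le\delta_n$ and $\sup_t\|\bu(t)\|_{C^1}\le\delta_n$, the smooth solution exists on $[t_0,T]$, and
\begin{align}
\|\Psi(t)\|_{C^1}&\lesssim e^{-c(t-t_0)}\|\Psi(t_0)\|_{C^1}+\sup_\tau\|\bu(\tau)\|_{C^1},\label{T1}\\
\|\Psi(t)\|_{H^n}&\lesssim e^{\gamma_n(t-t_0)}\|\Psi(t_0)\|_{H^n}+\int_{t_0}^te^{\gamma_n(t-\tau)}\|\bu(\tau)\|_{H^n}\,d\tau.\label{T2}
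\end{align}
Two such solutions satisfy $|\Psi-\Psi'|\lesssim e^{-c(t-t_0)}$. If $B(y,0,\bu)\equiv0$, the last term of \eqref{T1} can be omitted.
\end{lmm}

\begin{proof}
Multiplying $\Psi$ by $\exp\big(t_1^{-1}\int_0^{t_1}(t_1-\tau)c_0\circ\phi_{-\tau}\,d\tau\big)$ replaces $c_0$ by its average. So we may assume $c_0\ge3c>0$. Given $\eta>0$ and a Riemannian metric $e$ on $Y$, put $e_\eta=\int_0^{t_2}e^{-2\eta\tau}\phi_{-\tau}^*e\,d\tau$. For large $t_2$,
\begin{equation}\label{lyap}
\Lie_{A_0}e_\eta=e-e^{-2\eta t_2}\phi_{-t_2}^*e-2\eta e_\eta\ge-2\eta e_\eta .
\end{equation}

First use the metric $e_c$, and write $D=\partial_t+A\cdot\nabla$. While $\Psi$ and $\bu$ are small in $C^1$, the equation and \eqref{lyap} give
\[
D|\Psi|\le-2c|\Psi|+C|\bu|,\qquad D|\nabla\Psi|\le-\tfrac32c|\nabla\Psi|+C|\Psi|+C\|\bu\|_{C^1}.
\]
If $B(y,0,\bu)\equiv0$, the terms in $\bu$ are absent. Backward characteristics stay in $Y$, so \eqref{T1} follows by continuity. It keeps $\Psi$ small in $C^1$, and hence the solution continues up to $T$. For two solutions, $D(\Psi-\Psi')=(-c_0+O(\delta_n))(\Psi-\Psi')$, which gives the contraction.

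Now use $e_\eta$ and apply $\nabla^j$, $j\le n$, to the equation. Modulo lower derivatives of $\Psi$, the commutator with $A_0\cdot\nabla$ is the action of $\nabla A_0$ on each of the $j$ indices of $\nabla^j\Psi$. By \eqref{lyap}, its inner product with $\nabla^j\Psi$ is at least $-j\eta|\nabla^j\Psi|^2$. By \eqref{moser}, both the commutator with $(A-A_0)\cdot\nabla$ and $\nabla^j(B+c_0\Psi)$ are bounded in $L^2$ by $C(\delta_n\|\Psi\|_{H^n}+\|\bu\|_{H^n})$. The boundary flux has a favorable sign. Thus
\[
\frac{d}{dt}\|\nabla^j\Psi\|_{L^2}\le(j\eta+C'_\eta)\|\nabla^j\Psi\|_{L^2}+C\Big(\sum_{i<j}\|\nabla^i\Psi\|_{L^2}+\delta_n\|\Psi\|_{H^n}+\|\bu\|_{H^n}\Big),
\]
where $C'_\eta=1+\sup|\operatorname{div}A_0|$ does not depend on $n$.

Sum over $j$ with rapidly decreasing weights, and then choose $\delta_n$ small. This gives \eqref{T2} with rate $n\eta+C'_\eta+1$. Finally, $\inf_{\eta>0}(n\eta+C'_\eta+1)=o(n)$.
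\end{proof}

\subsection{Wave equations}\label{s:wave}
Consider, for a symmetric 2-tensor $u$ and $g=g_0+u$, an equation
\begin{equation}\label{qlw}
g^{\mu\nu}\nabla_\mu\nabla_\nu u+Q(x,u,\nabla u)=F,\qquad Q\text{ smooth},\quad Q(x,0,0)=0.
\end{equation}

\begin{prop}\label{wave}
There is $\gamma_*>0$ such that for every $s\ge1$ and $\gamma\ge\gamma_*$ there is $\delta>0$ with the following property. Smooth solutions of \eqref{qlw} on $M_T$ with $\|u\|_{C^2}\le\delta$ satisfy
\begin{equation}\label{waveest}
\|u\|_{s,\gamma}\lesssim\|F\|_{s-1,\gamma}+\sum_{j\le s}\|\nabla^ju|_{t=0}\|_{L^2(X)} .
\end{equation}
\end{prop}

\begin{proof}
Let $W$ be $g^{\mu\nu}\nabla_\mu\nabla_\nu$ plus the linearization of $Q$ at $0$. Let $\mathsf n=-\operatorname{grad}_{g_0}t$. For large $\gamma_*$, the multiplier $e^{-2\gamma t}\mathsf n$ gives the standard estimate
\begin{equation}\label{basic}
\|w\|_{1,\gamma}\lesssim\|Ww\|_{0,\gamma}+\|(w,\nabla w)|_{t=0}\|_{L^2(X)},
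\end{equation}
which settles $s=1$. For $s\ge2$, let $R$ be the right side of \eqref{waveest} plus $\delta\|u\|_{s,\gamma}+\|u\|_{s-1,\gamma}$. By induction and absorption, it suffices to prove $\|u\|_{s,\gamma}\lesssim R$ with a constant independent of $\delta$. By \eqref{moser}, the nonlinear part of $Q$ and all commutators with $g^{-1}-g_0^{-1}$ contribute $O(R)$ below.

\emph{Between the horizons.} Apply \eqref{basic} to $w=\Lie_{K_1}\cdots\Lie_{K_j}u$, with $K_i\in\cK$ and $j\le s-1$. The $K_i$ are Killing for $g_0$, so $\|w\|_{1,\gamma}\lesssim R$. For $r_e<r<r_c$, the form $g_0^{-1}$ is positive definite on covectors annihilated by $\cK$. Hence, on compact subsets of this region, $g_0^{\mu\nu}\nabla_\mu\nabla_\nu$ is an elliptic operator on $X$, modulo lower order terms and terms containing a factor $\Lie_K$, $K\in\cK$. Interior elliptic estimates and downward induction on $j$ bound $e^{-\gamma t}\nabla^su$ in $L^2$ over any such compact set by $CR$.

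\emph{Near and beyond a horizon.} Let $\rho$ be $r_e-r$ or $r-r_c$. Let $\mathbf T$ be the energy-momentum tensor of $\nabla^{s-1}u$, formed with $\nabla$ and the positive fiber metric. Use the multiplier $e^{-2\gamma t-\lambda\rho}\mathsf n$. The fluxes through $t=T$ and the lateral boundary are nonnegative. Up to errors controlled by $R$, we may treat $\nabla^su$ as symmetric in its $s$ derivative indices, and the bulk term is $e^{-2\gamma t-\lambda\rho}$ times the quadratic form
\begin{equation}\label{bulk}
2\gamma\mathbf T(\mathsf n,\mathsf n)+\lambda\mathbf T(\mathsf n,-\operatorname{grad}_{g_0}\rho)+q_0+q_1
\end{equation}
in $\nabla^su$, computed with $g_0$. Here $q_0$ comes from the first order terms of $W$ and the derivatives of $\mathsf n$ and $g_0$, so that $|q_0|\le C_0|\nabla^su|^2$ with $C_0$ independent of $s$. The form $q_1$ comes from the $s-1$ terms in which one commuted derivative falls on $g_0^{\mu\nu}$.

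On $\rho\ge0$, the second term of \eqref{bulk} is nonnegative. It vanishes on a nonzero tensor only if $\rho=0$ and the tensor is $(d\rho)^{\otimes s}\otimes v$. There
\[
q_1=-(s-1)(\partial_\rho g_0^{\rho\rho})(\mathsf n\rho)|v|^2\ge0 .
\]
Choose $\gamma_*$, independently of $s$, so that $2\gamma_*\mathbf T(\mathsf n,\mathsf n)+q_0$ is positive definite. By compactness, \eqref{bulk} is then positive definite on $\rho\ge0$ for some large $\lambda=\lambda(s)$, and hence on $\rho\ge-2\rho_0$ for some $\rho_0>0$. Cut the multiplier off in $-2\rho_0\le\rho\le-\rho_0$. The resulting error was bounded in the previous step, so $\|u\|_{s,\gamma}\lesssim R$.
\end{proof}

\section{Statement of the Theorem}\label{s:statement}
\subsection{Assumptions on the flow}\label{s:assume}
Let $V_0$ be the vector field $V$ for $g_0$, and $\phi_t$ its flow. Forward orbits end when they leave $X$. We use the conserved quantity
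\[
E=-\zeta(\partial_t)\quad(m=1),\qquad E=\Big(\sum_{K\in\cK}\zeta(K)^2\Big)^{1/2}\quad(m=0).
\]
For $m=0$, homogeneity gives $V=\hat V+\beta\,\xi\cdot\partial_\xi$ in polar coordinates, where $\hat V$ is a vector field on $S^*X=\{|\xi|=1\}$ and $\beta=V\log|\xi|$. We assume:
\begin{enumerate}
\item There is a smooth co-orientable hypersurface $\Gamma^u\subset\cP$, tangent to $V_0$ and \emph{transverse to the fibers} of $\cP\to X$. For some open $J\subset\R$, the map $E:\Gamma^u\to J$ is proper.
\item Over each compact subset of $J$, the field $V_0|_{\Gamma^u}$ is weakly expanding. If $w$ is a defining function of $\Gamma^u$ and $V_0w=-c_0w$, then $c_0$ is positive on average there.
\item If $m=1$, every sequence $\phi_{t_j}(z_j)$ with $z_j\in\cC$ and $t_j\to\infty$ has a subsequence converging to a point of $\Gamma^u$, and $E(\cC)\subset J$.
\item If $m=0$, then $\Gamma^u$ is conic and $J=(0,\infty)$. There is a compact smooth domain $Y_R\subset S^*X$ on which $\hat V_0$ is weakly expanding and strictly outward pointing at the boundary, and $-\beta_0$ is positive on average. Every backward orbit in $S^*X\setminus\Gamma^u$ enters the interior of $Y_R$.
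\end{enumerate}

\subsection{The moment estimate}
A \emph{moment} is a function
\[
\sM_a[f](t,x)=\int a(x,\xi,u(t,x))\,f(t,x,\xi)\,d\xi ,
\]
where $u=g-g_0$ and $a$ is smooth. If $m=0$, we require $a$ to be homogeneous of degree $1$ in $\xi$. The components of $\sT$ and of the right side of Einstein's equation are moments.

\begin{thm}\label{moment}
Under the assumptions of Section \ref{s:assume}, there are $c>0$ and $\gamma_n=o(n)$ such that for $n\ge2$ and $\gamma>\gamma_n$ there is $\delta>0$ with the following property. Let $g=g_0+u$ be a smooth metric on $M_T$ with
\begin{equation}\label{small}
\|u\|_{C^2(M_T)}+\sum_{K\in\cK}\int_0^T\|\Lie_Kg(t)\|_{L^\infty(X)}\,dt\le\delta .
\end{equation}
If $(\partial_t+V)f=0$ and $f_0=f|_{t=0}$ is smooth and supported in $\cC$, then every moment satisfies
\begin{equation}\label{momest}
|\sM_a[f](t,x)|\lesssim e^{-ct}\|f_0\|_{C^n},\qquad\|\sM_a[f]\|_{n,\gamma}\lesssim\|f_0\|_{C^n}\big(1+\|u\|_{n+1,\gamma}\big).
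\end{equation}
\end{thm}

\begin{rmk}
The count of derivatives in \eqref{momest} is that of the local existence theory. The new points are that the same weight appears on both sides, and that it is $o(n)$. Derivatives of $f$ itself need a weight proportional to $n$.
\end{rmk}

\section{Level set argument}\label{s:proof}
We first treat particles starting close to $\Gamma^u$, then reduce the general case to this one, and finally recover time derivatives. Fix $n$. We take for $c$ the smaller, and for $\gamma_n$ the larger, of the constants in the two applications of Lemma \ref{transport} below. No sign condition on $f$ is used. Put
\[
\bu=(u,\nabla u),\quad U(t)=\|\bu(t)\|_{H^n(X)},\quad G(t)=e^{\gamma_nt}+\int_0^te^{\gamma_n(t-\tau)}U(\tau)\,d\tau .
\]
The coefficients of $V$ are smooth functions of $(x,\xi,\bu)$.

\subsection{Propagation near the unstable manifold}
Choose open sets $J_1\Subset J_2\Subset J_3\Subset J$, each a finite union of intervals. For $m=1$ we require $J_1\supset E(\cC)$, and for $m=0$ we require $J_1\supset E(\Gamma^u\cap\{1\le|\xi|\le2\})$. By Sard's theorem we can arrange that $Y=\Gamma^u\cap E^{-1}(\overline{J_3})$ is a compact manifold with corners.

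By assumption (1), some vector field tangent to the fibers of $\cP\to X$ is transverse to $\Gamma^u$. Its flow gives coordinates $(y,w)\in Y\times[-w_0,w_0]$ in which \emph{the base point $x$ depends only on $y$}. Moreover $x:Y\to X$ is a submersion. Hence pullback from $X$ to $Y$ is bounded on $H^n$. So is integration over the fibers of $Y\to X$, for functions supported away from $E^{-1}(\partial J_3)$.

\begin{prop}\label{tube}
There is $\lambda_0>0$ such that the following holds for small $\delta$. Let $f$ solve $(\partial_t+V)f=0$ on $[t_0,T]$. Suppose that $f(t_0)$ is supported in
\[
\mathcal U=\{E(y)\in J_1,\ |w|<\lambda_0/2\}
\]
and that $\|f(t_0)\|_{C^1}\le\kappa$. Then $|\sM_a[f](t)|\lesssim\kappa e^{-c(t-t_0)}$ and
\begin{equation}\label{tubeest}
\|\sM_a[f](t)\|_{H^n(X)}\lesssim e^{\gamma_n(t-t_0)}\|f(t_0)\|_{H^n}+\kappa\big(G(t)+U(t)\big).
\end{equation}
\end{prop}

\begin{proof}
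Write $V=A'(y,w,\bu)\cdot\partial_y+B(y,w,\bu)\partial_w$ and $A_0=V_0|_Y$. Let $\chi(y)$ be a cutoff with values in $[0,1]$, equal to $1$ over $J_2$ and supported over $J_3$. Put $A=A_0+\chi(A'-A_0)$. This field is tangent to $E^{-1}(\partial J_3)$ and points outward over $\partial X$.

A moving graph $w=\Psi(t,y)$ is invariant under $\partial_t+A\cdot\partial_y+B\partial_w$ exactly when $\Psi$ solves \eqref{burgers}, with $\bu$ evaluated at $(t,x(y))$. Note that $\bu$ is not composed with $\Psi$. By assumption (2), Lemma \ref{transport} applies.

Take $\lambda_0\ll\delta_n$. By linearity we may assume that $\kappa$ is a fixed small multiple of $\lambda_0$. Then $w\mapsto w+f(t_0,y,w)$ is an increasing diffeomorphism of $[-\lambda_0,\lambda_0]$. For $|\lambda|\le\lambda_0$, let $\Psi^0_\lambda$ and $\Psi^1_\lambda$ solve \eqref{burgers} with initial values given by
\[
\Psi^0_\lambda(t_0,y)=\lambda,\qquad\Psi^1_\lambda(t_0,y)+f\big(t_0,y,\Psi^1_\lambda(t_0,y)\big)=\lambda .
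\]
These values are $O(\lambda_0)$ in $C^1$. So the solutions exist up to $T$ and are $O(\lambda_0+\delta)$ in $C^1$. The chain rule for the inverse of $(y,w)\mapsto(y,w+f)$ and \eqref{moser} give
\begin{equation}\label{inverse}
\int_{-\lambda_0}^{\lambda_0}\|\Psi^1_\lambda(t_0)\|_{H^n(Y)}\,d\lambda\lesssim1+\|f(t_0)\|_{H^n}.
\end{equation}

The cutoff does not affect the particles. Indeed, a modified orbit starting in $\mathcal U$ lies on one of the graphs $\Psi^0_\lambda$, so $|w|\lesssim\lambda_0+\delta$ along it. As long as $E(y)\in J_2$, it is a geodesic of $g$ with bounded momentum, and $|\frac d{dt}\zeta(K)|\lesssim|\Lie_Kg|$ for $K\in\cK$. By \eqref{small}, $E(y)$ changes by $O(\lambda_0+\delta)$. So it never leaves $J_2$ if $\lambda_0$ and $\delta$ are small.

We claim that for all $t\geq t_0$,
\begin{equation}\label{bag}
f(t,y,w)=\int_{-\lambda_0}^{\lambda_0}\Big(\mathbf 1_{\{w>\Psi^1_\lambda(t,y)\}}-\mathbf 1_{\{w>\Psi^0_\lambda(t,y)\}}\Big)\,d\lambda .
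\end{equation}
At $t=t_0$ the right side is $(w+f)-w$ for $|w|\le\lambda_0$, and $0$ otherwise. Both sides vanish near $|w|=w_0$, and both are constant along the modified orbits, which cannot cross the invariant graphs. This proves \eqref{bag}.

Write $d\xi=j(y,w)\,dw\,d\sigma(y)$, with $d\sigma$ a smooth density on the fibers $Y_x$ of $Y\to X$. Put $\tilde a(y,w,u)=\chi(y)\int_0^w(aj)(y,w',u)\,dw'$. Integrating \eqref{bag} gives
\[
\sM_a[f](t,x)=\int_{-\lambda_0}^{\lambda_0}\int_{Y_x}\Big(\tilde a(y,\Psi^0_\lambda,u)-\tilde a(y,\Psi^1_\lambda,u)\Big)\,d\sigma\,d\lambda .
\]
No derivative of $\Psi^i_\lambda$ occurs in this formula. The pointwise bound follows from $|\Psi^0_\lambda-\Psi^1_\lambda|\lesssim e^{-c(t-t_0)}$. By \eqref{moser}, the $H^n(X)$ norm is at most a constant times
\[
1+U(t)+\sum_{i=0,1}\int_{-\lambda_0}^{\lambda_0}\|\Psi^i_\lambda(t)\|_{H^n(Y)}\,d\lambda .
\]
Now \eqref{T2} and \eqref{inverse} give \eqref{tubeest}.
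\end{proof}

\subsection{Propagation to the unstable manifold}
Normalize $\|f_0\|_{C^n}=1$. We show that
\begin{equation}\label{spatial}
\begin{split}
|\sM_a[f](t)|&\lesssim(1+t)e^{-ct},\\
\|\sM_a[f](t)\|_{H^n(X)}&\lesssim U(t)+G(t)+\int_0^te^{\gamma_n(t-\tau)}G(\tau)\,d\tau .
\end{split}
\end{equation}
We use the usual finite time estimates for a linear transport equation whose coefficients are smooth functions of $\bu$, on a compact part of phase space. For $0\le t-t'\le T_1$ they read
\begin{equation}\label{finite}
\|f(t)\|_{C^1}\lesssim\|f(t')\|_{C^1},\quad\|f(t)\|_{H^n}\lesssim\|f(t')\|_{H^n}+\|f(t')\|_{C^1}\int_{t'}^tU\,d\tau,
\end{equation}
with constants depending on $T_1$.

\emph{Massive particles.} By assumption (3), $\phi_{T_1}(\cC)\subset\mathcal U$ for some $T_1$. For small $\delta$, therefore, $\supp f(T_1)\subset\mathcal U$. We obtain \eqref{spatial} from \eqref{finite} for $t\le T_1$, and from Proposition \ref{tube} for $t\ge T_1$.

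\emph{Massless particles.} These can linger at a horizon, so they keep arriving near $\Gamma^u$ at all times. The moments depend only on the intensity
\[
I[f](t,x,\omega)=\int_0^\infty f(t,x,\varsigma\omega)\,\varsigma^3d\varsigma,\qquad(x,\omega)\in S^*X,
\]
and $I=I[f]$ solves $(\partial_t+\hat V-4\beta)I=0$. By assumption (4), Lemma \ref{transport} applies on $Y_R$ to a small multiple of $I$. It gives
\begin{equation}\label{Iest}
\|I(t)\|_{C^1}\lesssim e^{-ct},\qquad\|I(t)\|_{H^n}\lesssim G(t)
\end{equation}
on $Y_R$.

Let $\psi\in C^\infty(S^*X)$ equal $1$ near $\Gamma^u$. Take its support so small that $(x,\varsigma\omega)\in\mathcal U$ for $(x,\omega)\in\supp\psi$ and $1\le\varsigma\le2$. By assumption (4) and compactness, the backward flow of $\hat V_0$ for some time $T_1$ maps a neighborhood of $\supp(1-\psi)$ into a compact subset of the interior of $Y_R$. For small $\delta$, the same holds for $\hat V$ on every time interval of length $T_1$. Apply \eqref{finite} to $I(t-T_1)$ cut off to $Y_R$, or to the initial data if $t\le T_1$. This extends \eqref{Iest} to $\supp(1-\psi)$. So the contribution of $(1-\psi)I$ satisfies \eqref{spatial}.

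The remaining part solves $(\partial_t+\hat V-4\beta)(\psi I)=q$, with $q=(\hat V\psi)I$ and
\[
\|q(\tau)\|_{C^1}\lesssim e^{-c\tau},\qquad\|q(\tau)\|_{H^n}\lesssim G(\tau)+U(\tau).
\]
Fix $\chi_1\in C_c^\infty((1,2))$ with $\int\chi_1(\varsigma)\varsigma^3d\varsigma=1$. Let $f^{\mathrm{in}}$ solve the Vlasov equation with data $\chi_1(|\xi|)\psi I(0)$ at time $0$. Let $f^\tau$ solve it with data $\chi_1(|\xi|)q(\tau)$ at time $\tau$. Duhamel's formula gives
\[
\psi I(t)=I[f^{\mathrm{in}}](t)+\int_0^tI[f^\tau](t)\,d\tau .
\]
Proposition \ref{tube} applies to $f^{\mathrm{in}}$, and to $f^\tau$ with $\kappa=Ce^{-c\tau}$. Integrating in $\tau$ yields \eqref{spatial}.

\subsection{Combining estimates}
The first line of \eqref{spatial} is the first estimate in \eqref{momest}, with a smaller $c$. Since $\gamma>\gamma_n$, the second line and Young's inequality give
\begin{equation}\label{spatial2}
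\|e^{-\gamma t}\sM_a[f]\|_{L^2([0,T];H^n(X))}\lesssim1+\|u\|_{n+1,\gamma}.
\end{equation}

It remains to include time derivatives. As $V$ is divergence free, in local coordinates
\[
\partial_t\sM_a[f]=-\sum_i\partial_{x^i}\sM_{a\partial_{\xi_i}H}[f]+\int\big((\partial_t+V)a\big)f\,d\xi .
\]
The last integral has the form $\sM_{a'}[f]+\nabla u\cdot\sM_{a''}[f]$. By induction, a spacetime derivative of $\sM_a[f]$ of order at most $n$ is a finite sum of terms
\[
\nabla^{j_1}u\cdots\nabla^{j_l}u\;\partial_x^{\iota}\sM_{a'}[f],\qquad j_1+\dots+j_l+|\iota|\le n,
\]
with bounded coefficients. The proof of \eqref{moser} applies to these on each slab: use the Gagliardo-Nirenberg inequality on the slab for $u$, and on each time slice for the bounded function $\sM_{a'}[f]$. Together with \eqref{spatial2}, this proves Theorem \ref{moment}. \qed

\section{Application to Kerr-de Sitter spacetimes}\label{s:app}
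\subsection{The unstable manifold for massless particles}
In this subsection $\xi_t,\xi_r,\xi_\theta,\xi_\varphi$ are Boyer-Lindquist momenta. Set $\hat\alpha=\Lambda\mk a^2/3$ and
\begin{gather*}
\Delta=(r^2+\mk a^2)(1-\Lambda r^2/3)-2\mk mr,\qquad\Delta_\theta=1+\hat\alpha\cos^2\theta,\\
\Pi(r)=(1+\hat\alpha)\big((r^2+\mk a^2)\xi_t+\mk a\xi_\varphi\big),\quad
\mathcal Q=\Delta_\theta\xi_\theta^2+\frac{(1+\hat\alpha)^2(\mk a\xi_t\sin^2\theta+\xi_\varphi)^2}{\Delta_\theta\sin^2\theta}.
\end{gather*}
Along null geodesics, $\xi_t,\xi_\varphi,\mathcal Q$ are constant and $(r^2+\mk a^2\cos^2\theta)^2(p^r)^2=\Pi^2-\Delta\mathcal Q$. We use the following facts, valid in the full subextremal range; see \cite{PV}, which builds on \cite{Va}, and \cite[Section 5.2]{Jia}.
\begin{itemize}
\item On the trapped set $\Gamma$, the function $\Pi$ has no zero in $[r_e,r_c]$, and $\Pi^2/\Delta$ has exactly one critical point $r_*(\xi_t,\xi_\varphi)$ in $(r_e,r_c)$, a nondegenerate minimum. The set $\Gamma$ is given by $r=r_*$, $\xi_r=0$.
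\item In $S^*X$, the set $\Gamma$ is a compact manifold of codimension $2$, normally hyperbolic of every order. In particular the flow on $T\Gamma$ grows subexponentially. Near $\Gamma$, the unstable manifold has a defining function $\xi_r-S(r,\xi_t,\xi_\varphi)$.
\item The set $\mathcal R\subset S^*X$ of horizon generators is a source in all normal directions. The flow on it is a rigid rotation, along which $|\xi|$ decays exponentially. Every backward orbit in $S^*X$ tends to $\mathcal R$ or to $\Gamma$.
\end{itemize}

\begin{prop}\label{massless}
For $m=0$, the assumptions of Section \ref{s:assume} hold for every subextremal $g_0$.
\end{prop}

\begin{proof}
Let $\Gamma^u$ be the full unstable manifold. On it $\mathcal Q=(\Pi^2/\Delta)(r_*)>0$. So $p^r\ne0$ on $\Gamma^u\setminus\Gamma$, and these orbits leave $X$ with $r$ monotone. Hence $\Gamma^u$ is a conic co-orientable hypersurface, compact in $S^*X$, on which $E>0$. Assumption (2) follows from normal hyperbolicity and Remark \ref{core}. Assumption (4) follows from the same remark, with $Y_R$ a small tubular neighborhood of $\mathcal R$.

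It remains to prove transversality to the fibers. At $\Gamma$, the vector $\partial_{\xi_r}$ is tangent to the null cone and transverse to $\Gamma^u$. At other points of $\Gamma^u$ we have $p^r\ne0$. So $\xi_t$ and the angular part of $\zeta$, which is an element of $T^*\mathbb S^2$, are local coordinates on the null cone over a fixed $x$. In these coordinates the function
\[
\mathcal D=\min_{r_e<r'<r_c}\frac{|\Pi(r')|}{\Delta(r')^{1/2}}-\mathcal Q^{1/2}
\]
is smooth near the point and vanishes on $\Gamma^u$.

Consider the convex cone on which $\Pi$ has its given sign throughout $[r_e,r_c]$. There $\mathcal D$ is concave, being a minimum of linear functions minus a seminorm. The cone contains a point with $\xi_\theta=0$ and $\xi_\varphi=-\mk a\xi_t\sin^2\theta$, where $\mathcal Q=0$ and so $\mathcal D>0$. A zero of $\mathcal D$ is therefore not a critical point. Thus the fiber differential of $\mathcal D$ is nonzero, as required.
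\end{proof}

\subsection{The unstable manifold for massive particles}\label{s:massive}
Let $\mk a=0$, $m=1$ and $\mu=1-2\mk m/r-\Lambda r^2/3$. In our coordinates the mass shell is
\begin{equation}\label{shell}
-\varpi E^2+2\upsilon E\xi_r+\mu\xi_r^2+L^2/r^2=-1,\qquad p^t=\varpi E-\upsilon\xi_r>0.
\end{equation}
Here $L$ is the total angular momentum. The smooth functions $\upsilon(r)$ and $\varpi=(1-\upsilon^2)/\mu>0$ describe the slicing, with $\upsilon(r_e)=-1$ and $\upsilon(r_c)=1$. In proper time,
\begin{equation}\label{radial}
\dot r=\upsilon E+\mu\xi_r,\quad\dot r^2=E^2-W_L,\quad\ddot r=-\tfrac12W_L',\quad W_L=\mu\Big(1+\frac{L^2}{r^2}\Big).
\end{equation}

We have $W_L'>0$ for $r\le3\mk m$. For $r>3\mk m$,
\[
W_L'=\frac{2(r-3\mk m)}{r^4}\big(\ell(r)-L^2\big),\qquad\ell(r)=\frac{r^2(\mk m-\Lambda r^3/3)}{r-3\mk m}.
\]
The derivative $\ell'$ has the sign of $3\mk m(r-6\mk m)-\Lambda r^3(4r-15\mk m)$, so it is negative on $[15\mk m/4,6\mk m]$. Consider the quotient $3\mk m(r-6\mk m)/(r^3(4r-15\mk m))$. Its derivative has the sign of $(r-3\mk m)(15\mk m-2r)$. It equals $1/(9\mk m^2)>\Lambda$ at $r=3\mk m$, and $4/(5625\mk m^2)$ at $r=15\mk m/2$. Hence $\{\ell'\ge0\}$ is empty if $\Lambda\mk m^2>4/5625$, and is otherwise an interval $[r_1,r_2]\subset(6\mk m,\infty)$, on which $\ell>0$.

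The circular orbit at radius $r$ has energy $e(r)=\mu(1-3\mk m/r)^{-1/2}$, and $(e^2)'=\mu\ell'/r^2$. Thus $\cI=[e(r_1),e(r_2)]$, which is \eqref{interval}. Note that $e<1$ for $r>4\mk m$.

\begin{lmm}\label{orbits}
Suppose a geodesic with energy $E\notin\cI$ stays in $X$ for all negative proper times. Then $W_L$ has a unique global maximum point $r_L$, which is nondegenerate. Moreover $E=W_L(r_L)^{1/2}$, and $r\to r_L$ in the past.
\end{lmm}

\begin{proof}
By \eqref{radial}, $r$ is periodic around a local minimum of $W_L$ or tends to a critical point. In both cases the geodesic meets the static region, so $E>0$. The function $W_L$ has at most one critical point in each interval of monotonicity of $\ell$. Those outside $[r_1,r_2]$ are nondegenerate maxima. If none lies in $[r_1,r_2]$, there is exactly one and we are done.

Otherwise let $r'\in[r_1,r_2]$ be critical. There is a critical point $r''\ge r_2$ such that $W_L$ increases on $[r',r'']$ and decreases afterwards. Therefore
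\[
e(r_1)^2\le W_L(r')\le W_L(r'')\le e(r_2)^2 .
\]
So periodic orbits, and orbits tending to $r'$ or $r''$, have $E\in\cI$. Our geodesic must then tend to a maximum at some $r_L<r_1$, with $E^2=W_L(r_L)\ge W_L(r')$. As $E\notin\cI$, this forces $E>e(r_2)$, and $r_L$ is the unique global maximum point.
\end{proof}

\begin{prop}\label{massive}
In case (b) of Theorem \ref{main}, the assumptions of Section \ref{s:assume} hold with $J=\R\setminus\cI$.
\end{prop}

\begin{proof}
Let $E_L=(\max W_L)^{1/2}$. By Lemma \ref{orbits}, applied to circular orbits, $r_L$ and $E_L$ are smooth functions of $L^2$ where $E_L\in J$. Over these values of $L$ define
\[
\Gamma^u=\Big\{\xi_r=\mu^{-1}\Big(\operatorname{sgn}(r-r_L)\big(E_L^2-W_L(r)\big)^{1/2}-\upsilon E_L\Big)\Big\}.
\]
The function multiplying $\mu^{-1}$ is smooth and vanishes at both horizons. So $\Gamma^u$ is a smooth graph, transverse to $\partial_{\xi_r}$. It consists of the geodesics in Lemma \ref{orbits}. Since $E_L\to\infty$ as $L\to\infty$, assumption (1) holds.

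On the trapped set $\{r=r_L,\ \dot r=0\}$, the flow is the Hamilton flow on $T^*\mathbb S^2$ of a function of $L^2$. Its derivative grows at most linearly. The normal rates are $\pm(-W_L''(r_L)/2)^{1/2}/p^t\neq0$. Remark \ref{core} gives assumption (2).

For (3), we first show that forward orbits from $\cC$ stay in a compact set. Along them $E$ and $L$ are bounded. If $|\xi_r|$ is large, \eqref{shell} shows that $r$ is near a horizon and that $\xi_r$ has the sign of $\mu'$. Then $\dot\xi_r=-\frac12\mu'\xi_r^2+O(|\xi_r|)$, so $|\xi_r|$ decreases. Hence a sequence as in (3) has a limit point, whose backward orbit is relatively compact. By Lemma \ref{orbits}, this point lies in $\Gamma^u$.
\end{proof}

\subsection{The gauge and the linearized vacuum equation}
Following \cite{HV}, put
\[
\Upsilon(g)_\mu=g_{\mu\nu}g^{\kappa\lambda}\big(\Gamma(g)^\nu_{\kappa\lambda}-\Gamma(g_0)^\nu_{\kappa\lambda}\big),\qquad P(g)=\Ric(g)-\Lambda g-\tilde\delta^*\Upsilon(g).
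\]
Here $\Gamma(g)$ denotes Christoffel symbols, and $\tilde\delta^*$ is the symmetric gradient $\delta^*$ of $g_0$ plus a stationary term of order zero. Let $L_b=D_{g_b}P$. Let $\chi(t)$ be a cutoff equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Put $\bar g_b=g_0+\chi(g_b-g_0)$. With $g'(b')$ the derivative of $g_b$ at $b_0$ in the direction $b'$, define
\[
Z(b',\vartheta)=(D_{g_0}\Ric-\Lambda)\big(\chi g'(b')\big)+\tilde\delta^*\vartheta .
\]
We import the following result.

\begin{thm}[{\cite[Sections 4, 5.1, 10]{HV} for $\mk a=0$; \cite{HPV} in general}]\label{linear}
Let $g_0$ be mode stable. There are a choice of $\tilde\delta^*$ and a finite-dimensional space $\Theta$ of smooth one-forms supported in $1\le t\le2$ such that the following holds for all small $\alpha>0$ and some $d$. For $b$ near $b_0$, there is a linear map
\[
\mathcal Z_b:\ e^{-\alpha t}H^d(M)\times H^{d+1}(X)\times H^d(X)\ni(F,v_0,v_1)\longmapsto z=(b',\vartheta),\quad\vartheta\in\Theta,
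\]
jointly continuous in $b$ and its argument, such that the solution of $L_bv+Z(z)=F$ with Cauchy data $(v_0,v_1)$ satisfies, uniformly in $b$,
\[
|z|+\|e^{\alpha t}v\|_{L^2(M)}\lesssim\|e^{\alpha t}F\|_{H^d(M)}+\|v_0\|_{H^{d+1}}+\|v_1\|_{H^d}.
\]
\end{thm}

We recall how $\Theta$ arises in these works. High energy estimates expand solutions for $L_{b_0}$ into finitely many non-decaying generalized modes and a decaying remainder. By constraint damping, the modes are annihilated by $D_{g_0}\Upsilon$. By mode stability, they have the form $g'(b')+\delta^*\omega$. For $\tilde v=\chi g'(b')+\delta^*(\chi\omega)$ one has $L_{b_0}\tilde v=Z(b',-D_{g_0}\Upsilon\,\tilde v)$. So the forms $D_{g_0}\Upsilon\,\tilde v$ span a space $\Theta$ with which all these modes can be removed. This persists for nearby $b$ by the perturbation theory of \cite[Section 5.1]{HV}.

\subsection{Proof of Theorem \ref{main}}
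Let $\mathsf S=\sT-\frac12(\operatorname{tr}_g\sT)g$. For $z=(b-b_0,\vartheta)$, consider the reduced system
\begin{equation}\label{reduced}
P(g)+\tilde\delta^*\big(\Upsilon(\bar g_b)+\vartheta\big)=\mathsf S,\qquad(\partial_t+V)f=0 .
\end{equation}
Choose Cauchy data for $g$ that induce $(h,k)$, have the lapse and shift of $g_0$, and satisfy $\Upsilon(g)=0$ at $t=0$. They do not depend on $z$, and they differ from those of $g_0$ by a pair $(v_0,v_1)$ of size $O(\epsilon)$.

Every solution of \eqref{reduced} with these data solves \eqref{EV}. Indeed, $\sT$ is divergence free. By the Bianchi identity, $\Upsilon(g)-\Upsilon(\bar g_b)-\vartheta$ therefore solves a homogeneous wave equation. Its Cauchy data vanish by the constraints.

We use the standard local theory for \eqref{reduced} \cite{CB,Ri}. Smooth solutions exist, are unique, and depend continuously on $z$. They continue as long as $g-g_0$ stays small in $C^N$, for $N$ large. This includes $m=0$, since on bounded time intervals the momentum support stays compact and away from zero. No lateral boundary condition is needed.

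\emph{Choice of constants.} Theorem \ref{moment} applies, by Propositions \ref{massless} and \ref{massive}. Fix $\alpha\le c/2$ and $d$ as in Theorem \ref{linear}, and put $\alpha_0=2\alpha/3$. We may assume that $N\ge d+2$ and that $N$ is large enough for the local theory. Put $\gamma=\max(\gamma_*,\gamma_{s-1}+1)$. Since $\gamma=o(s)$, we can fix $s$ so large that
\begin{equation}\label{choice}
\nu_0(\gamma+c)\le\alpha/3,\qquad\nu_0:=\frac{N+3}{s-1}.
\end{equation}
Take $s_0=s+2$, and assume $0<\epsilon\le\epsilon_0$, with $\epsilon_0$ chosen last. On a slab of unit length,
\begin{equation}\label{interp}
\|w\|_{C^N}\lesssim\|w\|_{L^2}^{1-\nu_0}\|w\|_{H^{s-1}}^{\nu_0}.
\end{equation}

\emph{A priori estimates.} Write $v=g-\bar g_b$, and suppose the solution exists on $M_T$ with
\begin{equation}\label{boot}
|z|\le\epsilon^{3/4},\qquad\sum_{j\le N}\sup_{M_T}e^{\alpha_0t}|\nabla^jv|\le\epsilon^{3/4}.
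\end{equation}
Then \eqref{small} holds, because $\Lie_K\bar g_b$ is $O(|z|)$ and supported in $1\le t\le2$. Up to a constant factor, the first equation of \eqref{reduced} has the form \eqref{qlw} for $u=g-g_0$. Its source is $\mathsf S$ plus a term that is $O(|z|)$ with all derivatives. Proposition \ref{wave} and Theorem \ref{moment} give
\[
\|u\|_{s,\gamma}\lesssim\epsilon+|z|+\|\mathsf S\|_{s-1,\gamma},\qquad\|\mathsf S\|_{s-1,\gamma}\lesssim\epsilon\big(1+\|u\|_{s,\gamma}\big).
\]
For small $\epsilon$ we absorb the last term and obtain
\begin{equation}\label{high}
\|v\|_{s,\gamma}\lesssim\epsilon+|z|,\qquad\|\mathsf S\|_{s-1,\gamma}+\|\sT\|_{s-1,\gamma}\lesssim\epsilon .
\end{equation}
Interpolate this with the pointwise bound in \eqref{momest}, using \eqref{choice} and \eqref{interp}:
\begin{equation}\label{Sdecay}
|\nabla^j\mathsf S|+|\nabla^j\sT|\lesssim\epsilon e^{-5\alpha t/3},\qquad j\le N.
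\end{equation}

Put $F=L_bv+Z(z)$, and expand \eqref{reduced} in $v$ and $z$. Since $\bar g_b=g_b$ is a vacuum metric for $t\geq2$, the difference $F-\mathsf S$ consists of three kinds of terms: terms quadratic in $v$, terms of size $|z||v|$ supported in $t\le2$, and terms of size $|z|^2$ supported in $t\le2$. They involve at most two derivatives of $v$. By \eqref{boot} and \eqref{Sdecay},
\[
|\nabla^jF|\lesssim(\epsilon+\epsilon^{3/2})e^{-4\alpha t/3}\quad\text{on }M_T,\qquad j\le d .
\]
Extend $F$ past $t=T$ by a fixed reflection formula of order $d$, using its values on $[T-1,T]$, and cut it off before $T+1$. The extension $F_{T,z}$ satisfies $\|e^{\alpha t}F_{T,z}\|_{H^d(M)}\lesssim\epsilon$. Define
\[
\Phi_T(z)=z-\mathcal Z_b(F_{T,z},v_0,v_1)=z+O(\epsilon).
\]

Suppose that $\Phi_T(z)=0$. By uniqueness, $v$ agrees on $M_T$ with the decaying solution of Theorem \ref{linear}. Hence $|z|+\|e^{\alpha t}v\|_{L^2(M_T)}\lesssim\epsilon$. Interpolating with \eqref{high} gives
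\begin{equation}\label{improved}
|z|+\sum_{j\le N}\sup_{M_T}e^{\alpha_0t}|\nabla^jv|\le C\epsilon .
\end{equation}
For small $\epsilon$, this strictly improves \eqref{boot}.

\emph{Choice of $z$.} Let $\mathcal O$ be the set of pairs $(T,z)$, $T\ge1$, for which the solution exists on $M_T$ and both inequalities in \eqref{boot} are strict. It is relatively open, and $(T,z)\mapsto\Phi_T(z)$ is continuous on it.

The zeros of this map with $T$ in a compact interval form a compact subset of $\mathcal O$. Indeed, let $(T,z)$ be a limit of zeros. By continuous dependence, the solution for $z$ satisfies \eqref{improved} for as long as it exists, up to time $T$. So it continues to $M_T$, and $(T,z)$ is a zero in $\mathcal O$. By homotopy invariance, the Brouwer degree of $\Phi_T$ at $0$ on the slice $\mathcal O_T$ is independent of $T$.

On $M_1$ the solution does not depend on $z$, and $v=O(\epsilon)$. So $\mathcal O_1$ is the ball $|z|<\epsilon^{3/4}$. As $\Phi_1(z)=z+O(\epsilon)$, the degree is $1$. Thus $\Phi_T$ has a zero $z_T$ for every $T$.

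Let $z$ be a limit point of $z_T$ as $T\to\infty$. By the same continuation argument, the solution for $z$ is global and satisfies \eqref{improved} and \eqref{Sdecay} for all $T$. Finally, $\bar g_b-g_b$ is $O(\epsilon)$ and supported in $t\le2$. This proves \eqref{decay}. \qed

\subsection{Proof of Proposition \ref{sharp}}
By Section \ref{s:massive}, $E_0^2$ is the value of some $W_{L_0}$ at a nondegenerate local minimum $r_0$. Choose $r_-<r_0<r_+$ in the static region with $W_{L_0}(r_\pm)>E_0^2$. Let $f_0\geq0$ be a small multiple of a fixed nonzero spherically symmetric function, supported close to the corresponding circular orbits.

For spherically symmetric data, keep the radial eigenvalue of $k$ equal to that of $k_0$. The constraints then become a regular system of ordinary differential equations in $r$ for $h_{rr}$ and the angular eigenvalue of $k$. So there are data with this $f_0$ and arbitrarily small $\epsilon$.

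Suppose \eqref{decay} holds for these data, with $N\geq1$. The energy, the axial angular momentum and Carter's constant of $g_b$ are conserved by the geodesic flow of $g_b$. Since $g-g_b$ is $O(\epsilon e^{-\alpha_0t})$ in $C^1$, they change by $O(\epsilon)$ along a geodesic of $g$, as long as $r\in[r_-,r_+]$. (The momentum is bounded by the energy there.) The radial equation of $g_b$ and the bound $|b-b_0|\le C\epsilon$ then give
\[
\dot r^2=E^2-W_L(r)+O(\epsilon),
\]
where $E$ and $L$ are the initial values. The right side is negative at $r_\pm$. Hence all particles stay in a fixed compact subset of $\cP$ forever. By Liouville's theorem $\int f\,dx\,d\xi$ is a positive constant, so $\|\operatorname{tr}_g\sT(t)\|_{L^1(X)}$ is bounded below. This contradicts \eqref{decay}. \qed

\end{document}
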